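\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbf R}}
\newcommand{\nn}{{\mathbf n}}
\newcommand{\Hess}{{\operatorname{Hess}}}
\newcommand{\dv}{{\operatorname{div}}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\eps}{\varepsilon}

\title{Level Set Method; the Hessian through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Colding and Minicozzi recently bounded the Hessian of a solution of the level set equation along one level set in $\RR^3$, for as long as that level set is smooth. We show that the solution is $C^{1,1}$ in a full neighborhood of the level set, through all of its spherical and cylindrical singularities, up to and including the first time that it has a singularity of any other kind. This is optimal: the gradient can be discontinuous if one goes any further in time. It follows that solutions in $\RR^3$ are $C^{1,1}$ for all time, away from the critical levels of the initial function and countably many others. The bound through spherical and cylindrical singularities holds in every dimension.
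\end{abstract}
\maketitle

\section{Introduction}

A closed hypersurface that moves by mean curvature becomes singular in finite time. The level set method of Osher and Sethian, \cite{OS}, continues the motion by writing the hypersurface as the zero set of a function $u(x,t)$ and solving
\begin{align}\label{e:lse}
u_t=|\nabla u|\,\dv\,\frac{\nabla u}{|\nabla u|}\, ,\qquad u(\cdot,0)=u_0\, .
\end{align}
Evans and Spruck, \cite{ES}, and Chen, Giga and Goto, \cite{ChGG}, proved that there is a unique viscosity solution. It is Lipschitz if $u_0$ is smooth, and the equation, which has no diffusion across the levels, gives no reason to expect more. For mean convex flows more is true. There $u=a(x)-t$, and the arrival time $a$ is $C^{1,1}$, by the estimates of \cite{HK}, and twice differentiable, \cite{CM2}, though in general not $C^2$, \cite{CM3}.

Without mean convexity, the first Hessian bound is recent. Colding and Minicozzi, \cite{CM4}, showed that in $\RR^3$ the Hessian is bounded on the zero level before its first singular time, provided that tangent flows are unique; a proof of this uniqueness is given in the preprint \cite{OA}. Their bound concerns one level, during the time that it is smooth. It does not give $C^{1,1}$ regularity near a singular point, since nearby levels may become singular first, and it does not apply at later times. We prove $C^{1,1}$ regularity near the level and past singularities, and we find the time at which it can break down. Our standing assumption is:
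\begin{enumerate}
\item[($\star$)] $u_0\in C^\infty(\RR^{n+1})$ is constant outside a compact set, $0$ is a regular value of $u_0$, and $\Sigma=\{u_0=0\}$ is not empty.
\end{enumerate}
A singular point is {\it cylindrical} if it has a tangent flow that is a round shrinking sphere or cylinder of multiplicity one. Otherwise it is {\it non-generic}. Let $T_*\in(0,\infty]$ be the first time at which the flow of $\Sigma$ has a non-generic singular point. There can be many singular times before $T_*$. In $\RR^3$, $T_*=\infty$ for every sphere and for an open dense set of surfaces, \cite[Corollaries 1.3 and 1.4]{BK2}.

\begin{Thm}\label{t:main}
Assume ($\star$) and $n=2$. There are $c_1>0$ and $C$ so that, for every finite $t\le T_*$, the function $u(\cdot,t)$ is $C^{1,1}$ on the open set $\{|u(\cdot,t)|<c_1\}$, with
\[
|\Hess_u|\le C\, .
\]
\end{Thm}

As usual, bounds for the Hessian of a $C^{1,1}$ function hold almost everywhere. Before the first singular time $u$ is smooth near the zero level, so Theorem~\ref{t:main} contains the bound of \cite{CM4}. We do not use uniqueness of tangent flows. Before $T_*$, the dimension plays no role:

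\begin{Thm}\label{t:cyl}
Assume ($\star$), with $n$ arbitrary, and let $T<T_*$. Then the conclusion of Theorem~\ref{t:main} holds for $t\le T$. If $T_*=\infty$, it holds for all $t$.
\end{Thm}

At a non-generic point the Hessian vanishes. For a shrinker $S$, let $\mu_1(S)$ be the bottom of the spectrum of $-L$, where $L=\Delta-\frac12\langle x,\nabla\,\cdot\,\rangle+|A|^2+\frac12$ is the stability operator of \cite{CM1}. The next theorem extends the decay estimate of \cite{CM4} from the zero level to a whole backward neighborhood.

\begin{Thm}\label{t:decay}
Assume ($\star$) and $n=2$, and let $(x_0,T_*)$ be a non-generic singular point. Let $\beta_0$ be the infimum of $-2(\mu_1(S)+1)$ over the tangent flows $S$ at this point. Then $\beta_0>0$, and for each $\beta<\beta_0$ there is $C$ so that, near $(x_0,T_*)$ and for $t\le T_*$,
\[
|\Hess_u|\le C\max\{|x-x_0|,\sqrt{T_*-t}\}^{\beta}\, .
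\]
\end{Thm}

We cannot replace $C^{1,1}$ by $C^2$ in Theorem~\ref{t:main}, by \cite{CM3}. Nor can the time interval be lengthened:

\begin{Thm}\label{t:sharp}
There is $u_0$ on $\RR^3$ satisfying ($\star$), with $T_*<\infty$, and a point $x_1$ with $u(x_1,T_*)=0$ and $\nabla u(x_1,T_*)\ne0$, such that $\nabla u=0$ at a sequence of points $(x_j,t_j)\to(x_1,T_*)$ with $t_j>T_*$. For no $c_1,\delta>0$ does the conclusion of Theorem~\ref{t:main} hold for $t\le T_*+\delta$.
\end{Thm}

Such levels are rare, and this gives partial regularity for all time.

\begin{Cor}\label{c:global}
Let $u_0\in C^\infty(\RR^3)$ be constant outside a compact set. There is a closed set $Z\subset\RR$, consisting of the critical values of $u_0$ and at most countably many other values, with the following property. For each compact $I\subset\RR\setminus Z$, the functions $u(\cdot,t)$, $t\ge0$, are $C^{1,1}$ near $\{u\in I\}$, with a uniform bound for the Hessian.
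\end{Cor}

Our constants are not explicit. For $n\ge3$ we do not reach the time $T_*$ itself; that case remains open.

{\it The method.} We start from the decomposition in \cite{CM4}. On a level, let $v=|\nabla u|^{-1}$ and let $v_s$ be its variation across the levels. The tangential, mixed and double normal parts of the Hessian give
\begin{align}\label{e:split}
|\Hess_u|\le\frac{|A|}{v}+2\,\frac{|\nabla^Tv|}{v^2}+\frac{|v_s|}{v^3}\, .
\end{align}
The function $v$ is a Jacobi field, and $v_s$ solves the Jacobi equation with a source. Past a singularity, however, neither is known to exist, so we use finite differences. The distance between the levels $c$ and $c+h$ is at most $C|h|(1+|H|)$. The second difference is then of order $h^2|H|^3$ at the edge of the region $|h|H^2\ll1$, where it is defined. A maximum principle with the weight $|H|^3$ carries this bound to the whole region, and Theorem~\ref{t:cyl} follows.

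At time $T_*$ we work on the levels $c\ne0$, which still have only cylindrical singularities. The task is to make the estimates uniform as $c\to0$. The barriers of \cite{CM4} are built on a fixed tangent flow. In their place we use a weight $\omega$ read off from $v$ itself, and we show by a blowup argument that $v$ is comparable to $\omega$ divided by the local scale. Instability of the tangent flows makes $\omega$ large near the singular point, and $|\Hess_u|\le C/\omega$.

{\it Earlier work.} Besides \eqref{e:split}, we take from \cite{CM4} the use of $|H|$ as a barrier and the roles of the weight $|H|^3$ and of instability. Comparison with time translates near mean convex singularities goes back to Hershkovits and White, \cite{HW}, and was made quantitative by Sz\'ekelyhidi, \cite{Sz}. Daniels-Holgate, Hershkovits and Sz\'ekelyhidi, \cite{DHS}, differentiate the flow once with respect to its initial data through nondegenerate singularities, and use a barrier like our $\Upsilon$. Lemma~\ref{l:semi} and its proof are modeled on the semi-local maximum principle and vanishing theorem of Bamler and Kleiner for Ricci flow, \cite{BK1}. The geometric inputs are the canonical neighborhoods of \cite{ChHH,BL}, multiplicity one, \cite{BK2}, and the one-sided flows of \cite{CCMS,CCS}. The example in Theorem~\ref{t:sharp} is the fattening surface of Ilmanen and White, \cite{IW}.

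\section{Preliminaries}

We write $X=(x,t)$, $|X|=\max\{|x|,|t|^{1/2}\}$ and $\cP_r(X)=B_r(x)\times(t-r^2,t]$. On the regular part of a flow, $\nn$ is a unit normal, $H=\dv\,\nn$, $\partial_t$ is the derivative along normal trajectories, and
\[
\cL=\partial_t-\Delta-|A|^2\, .
\]
A Jacobi field is a solution of $\cL w=0$ on the regular part. Both $H$ and $\langle x,\nn\rangle+2tH$ are Jacobi fields.

\subsection{The levels}

The solution $u$ is Lipschitz in $x$ and $t$. If $\psi$ is continuous and nondecreasing, then $\psi\circ u$ is a solution, and solutions satisfy the comparison principle on bounded cylinders, \cite{ES,ChGG,G}. Fix $t_0,c_0>0$ so small that $u$ is smooth, with $\nabla u\ne0$, on $\{|u|\le c_0,\ t\le2t_0\}$; see \cite[Lemma 2.1]{CM4}. We only need estimates for $t\ge t_0$.

A {\it flow} is a unit-regular integral Brakke flow of bounded entropy, identified with its support. Sequences of flows with a common entropy bound subconverge, their supports converge, and the convergence is smooth near each regular point of the limit, \cite{I,W}. For $|c|\le c_0$ there is a flow $\cM^c$ starting from $\{u_0=c\}$, and $\cM^c\subset\{u=c\}$. Let $T_*(c)$ be its first non-generic time. The next result follows from \cite{HW} and the mean convex neighborhood theorem, \cite{ChHH,BL}.

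\begin{Pro}\label{p:well}
For $t<T_*(c)$, $\cM^c$ is the only flow starting from $\{u_0=c\}$, it equals $\{u=c\}$, and $u-c$ changes sign across its regular part.
\end{Pro}

\subsection{Cylindrical points}

For a regular point $X$, let $r(X)$ be the supremum of the $r$ such that, in $\cP_r(X)$, the flow is a single smooth graph over the tangent plane at $X$, with slope at most one and $|A|\le1/r$. On $\cP_{r/2}(X)$ we then have $|\nabla^kA|\le C_kr^{-k-1}$.

A {\it model} is an ancient flow whose tangent flow at infinity is a round sphere or cylinder of multiplicity one, restricted to $t\le0$, where $0$ precedes the extinction time. It is {\it normalized} if it passes through the origin with $H=1$. A regular point $X$ is {\it $\eps$-canonical} if $H(X)\ne0$ and the flow, rescaled about $X$ by $|H(X)|$, is $\eps$-close in $C^{[1/\eps]}$ on $B_{1/\eps}\times[-1/\eps,0]$ to a normalized model. We use the following results of Bamler and Lai, \cite[Sections 1.2 and 1.3]{BL}, together with the compactness theorem of \cite{HK}; for $n=2$ see also \cite{ChHH}.

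\begin{Pro}\label{p:BL}
\begin{enumerate}
\item Models are smooth, convex, connected and noncollapsed, with $H>0$, $\sup H<\infty$ and $\inf H=0$. Normalized models are compact under smooth convergence on compact sets.
\item Let $\cN_i\to\cN$ be flows, $Y$ a cylindrical point of $\cN$, and $\eps>0$. There is a neighborhood $B\times J$ of $Y$ such that, for large $i$, every point of $\cN_i$ in $B\times J$ is cylindrical or $\eps$-canonical, and each segment $\{x\}\times J$, $x\in B$, meets $\cN_i$ at most once. We may take $\overline B$ to lie inside the neck of $\cN$ at the initial time of $J$.
\end{enumerate}
\end{Pro}

For small $\eps$, at an $\eps$-canonical point $r$ is comparable to $1/|H|$ and $|\nabla^TH|\le CH^2$, with dimensional constants. A family of flows is {\it tame} on a time interval if for each $\eps>0$ there is $r>0$ such that each of its points in this interval is cylindrical, or is $\eps$-canonical, or has $r(X)\ge r$.

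\begin{Lem}\label{l:tame}
The zero level has only cylindrical singularities for $t\le T$ if and only if $T<T_*$. In that case there is $c_1>0$ so that $T<T_*(c)$ for $|c|\le c_1$, and these levels are a tame family on $[t_0,T]$.
\end{Lem}

\begin{proof}
The first claim follows from Proposition~\ref{p:BL}(2) and compactness. If $c_i\to c$ and $T<T_*(c)$, then $\cM^{c_i}\to\cM^c$ up to a time beyond $T$, by Proposition~\ref{p:well}. Let $X_i\in\cM^{c_i}$ converge, with times in $[t_0,T]$. If the limit is regular, then $r(X_i)$ is bounded below. If not, Proposition~\ref{p:BL}(2) applies. Taking $c=0$ gives $c_1$, and letting $c$ range over $[-c_1,c_1]$ gives tameness.
\end{proof}

Fix a smooth even function $\gamma\ge\frac12$ with $\gamma(s)=|s|$ for $|s|\ge1$, and set $\Upsilon=\gamma(H)$. On a tame family,
\begin{align}\label{e:Ups}
r\ge\frac1{C\,\Upsilon}\, ,\qquad|\cL\Upsilon|\le C\, ,\qquad|\cL\Upsilon^3|\le C\,\Upsilon^5\, .
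\end{align}
The first bound is immediate and implies the third. For the second, $\cL\Upsilon=0$ where $|H|\ge1$, and the geometry is bounded elsewhere.

\subsection{Graphs}

Let $r\le r(X)$. Suppose that in $\cP_{r/2}(X)$ a second flow is the normal graph of a function $\phi$ that is $C^2$-small at the scale $r$. Then $\phi$ solves a homogeneous linear uniformly parabolic equation whose coefficients are bounded at this scale. Interior estimates bound $r^k|(\nabla^T)^k\phi|$ at $X$ by $C_k\sup|\phi|$, as they do for Jacobi fields. Expanding the equation gives
\begin{align}\label{e:Q}
\cL\phi=Q(\phi)\, ,\qquad|Q(\phi)|\le C\,r^{-3}\big(|\phi|+r|\nabla^T\phi|+r^2|\Hess^T_\phi|\big)^2\, ,
\end{align}
where $Q$ depends smoothly on the spatial $2$-jet of $\phi$ and $C=C(n)$.

\section{Maximum principles}\label{s:max}

This section shows that the singular set can be ignored in the maximum principle for functions that grow no faster than $|H|^3$. We call $g$ {\it admissible} if it is continuous and nonnegative on the regular part, and smooth where it is positive. Inequalities for $\cL g$ are imposed only where $g>0$. If their right side is nonnegative, they then hold everywhere in the viscosity sense.

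\begin{Lem}\label{l:semi}
For each $\theta>0$ there are $R$ and $\eps>0$ with the following property. Suppose that $X$ is $\eps$-canonical, that $g$ is admissible, and that on $\cP_{R/|H(X)|}(X)$
\[
g\le M\,|H|^3\, ,\qquad\cL g\le\eps\,M\,|H|^5\, .
\]
Then $g(X)\le\theta\,M\,|H(X)|^3$. Moreover, $|H|$ is comparable to $|H(X)|$ on this ball, with constants depending on $\theta$.
\end{Lem}

\begin{proof}
The last claim holds for any $R$ once $\eps$ is small. If the first fails, there are counterexamples $g_i$ with $R=i$ and $\eps=i^{-2}$. Normalize so that $M=1$, $X=0$ and $H(X)=1$. The flows subconverge to a normalized model. On it the upper half-relaxed limit $g$ of the $g_i$ is a viscosity subsolution of $\cL g\le0$, with $0\le g\le H^3$ and $g(0)\ge\theta$. Since $H$ is a Jacobi field, $q=g/H$ satisfies
\begin{align}\label{e:drift}
\partial_tq\le\Delta q+2\,\langle\nabla^T\log H,\nabla^Tq\rangle\, ,\qquad q\le H^2\, .
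\end{align}
As $H$ is bounded, $m=\sup q$ is finite, and it is positive. Choose $X_j$ with $q(X_j)\to m$. Then $H(X_j)$ is bounded above and below. Translate $X_j$ to the origin and pass to a limit again. We get a model and a function $q_\infty\le m$ that satisfies \eqref{e:drift}, with $q_\infty(0)=m$. By the strong maximum principle, $q_\infty\equiv m$ for $t<0$. So $H^2\ge m$ on the whole model, contradicting $\inf H=0$.
\end{proof}

\begin{Pro}\label{p:max}
Let $\cN$ belong to a family that is tame on $[t_1,t_2]$. Let $g$ be admissible for $t\le t_2$ and zero for $t\le t_1$. If $g/\Upsilon^3$ is bounded and $\cL g\le a\,\Upsilon^5$, with $a\ge0$, then $g\le C\,a\,\Upsilon^3$. Here $C$ depends only on the family and on $t_2-t_1$.
\end{Pro}

\begin{proof}
Let $q=e^{-K(t-t_1)}g/\Upsilon^3$, with $K$ to be chosen. Suppose that $G=\sup q>0$, and pick $X=(x,t)$ with $q(X)>\frac34G$. Take $R$ and $\eps$ from Lemma~\ref{l:semi} with $\theta=\frac12$.

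Suppose first that $X$ is $\eps$-canonical, with $|H(X)|$ so large that $\Upsilon=|H|$ on $\cP_{R/|H(X)|}(X)$. If $a\le\eps G$, the lemma with $M=Ge^{K(t-t_1)}$ gives $q(X)\le G/2$, which is false. So $G\le a/\eps$.

Otherwise $r(X)\ge2r$, where $r>0$ depends only on the family. On $\cP_r(X)$, where $q>0$,
\[
\big(\partial_t-\Delta-2\,\langle\nabla^T\log\Upsilon^3,\nabla^T\cdot\,\rangle\big)\,q\le(C-K)\,q+C\,a\, ,
\]
and the drift is bounded. The function $q(y,s)-\frac G{2r^2}(|y-x|^2+t-s)$ is at most $G/2$ on the parabolic boundary of $\cP_r(X)$. It therefore has a maximum off this boundary, at a point where $q>\frac34G$. There the left side above is at least $-CG$. For $K$ large this gives $G\le Ca$.
\end{proof}

\begin{Cor}\label{c:comp}
On a flow that is tame on $[t_1,t_2]$, let $w$ be a Jacobi field with $|w|/\Upsilon^3$ bounded. If $W\ge0$ is smooth, $\cL W\ge0$ and $|w|\le W$ at time $t_1$, then $|w|\le W$ on $[t_1,t_2]$. In particular, $\sup|w|/\Upsilon$ grows by at most a factor $e^{C(t_2-t_1)}$.
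\end{Cor}

\begin{proof}
Apply Proposition~\ref{p:max} to $(|w|-W)_+$, with $a=0$. For the last claim take $W$ to be a multiple of $e^{Ct}\Upsilon$ and use \eqref{e:Ups}.
\end{proof}

The next lemma lets us use blowup arguments at points that converge to a singular point.

\begin{Lem}\label{l:neck}
Let $\cN_i\to\cN$, let $Y$ be a cylindrical point of $\cN$, and let $Y_i\to Y$ be regular points of $\cN_i$. Let $w_i$ be Jacobi fields on $\cN_i$, defined in a fixed neighborhood of $Y$ up to the time of $Y_i$, with $0\le w_i\le C_0(1+|H|)$. Suppose that $w_i\to w$ locally smoothly on the regular part of $\cN$ before the time of $Y$.
\begin{enumerate}
\item If $w\equiv0$, then $w_i(Y_i)/|H(Y_i)|\to0$.
\item If $w>0$, then $\liminf w_i(Y_i)/|H(Y_i)|>0$.
\end{enumerate}
\end{Lem}

\begin{proof}
Fix $R$ large. Move $Y$ to the origin and magnify by a large fixed factor, scaling $w_i$ like $H$. Let $Q_i$ be the regular part of $\cN_i$ in $\overline B_R$, from time $-1$ to the time of $Y_i$. For large $i$, all points of $Q_i$ are $\eps$-canonical, $\cN_i$ is smoothly close to the cylinder in $B_{2R}$ at time $-1$, and afterwards it stays within $\sqrt{2n}+1$ of the axis. A large, almost flat piece of hypersurface does not fit in this tube. Writing $H$ for $|H|$, we therefore have on $Q_i$
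\[
H\ge h_0\, ,\qquad|\nabla^TH|\le C_1H^2\, ,\qquad w_i\le2C_0H\, ,
\]
with $h_0$ and $C_1$ dimensional. Since $(\partial_t-\Delta)|x|^2=-2n$ and $H^2\le n|A|^2$,
\[
\cL\Big(\frac{|x|^2}{R^2}H\Big)=-\frac{2nH+4\langle x,\nabla^TH\rangle}{R^2}\ge-\frac{C_2}R\,|A|^2\, .
\]
Set $\eps_R=C_2/(h_0R)$ and $Z=(|x|^2/R^2+\eps_R)H-C_2/R$. Since $\cL1=-|A|^2$, we get
\[
\cL Z\ge0\, ,\qquad\frac{|x|^2}{R^2}\,H\le Z\le\Big(\frac{|x|^2}{R^2}+\eps_R\Big)H\, .
\]
Let $m_i$ and $M_i$ be the minimum and maximum of $w_i/H$ on $Q_i$ at time $-1$. We claim that
\begin{align}\label{e:neck}
m_i(H-Z)\le w_i\le2C_0Z+M_iH\qquad\text{on }Q_i\, .
\end{align}
Both inequalities hold for $t=-1$ and for $|x|=R$. For either one, let $g$ be the positive part of the amount by which it fails, extended by zero. Then $g$ is admissible, $\cL g\le0$, and $g/H^3$ is bounded. Lemma~\ref{l:semi} gives $\sup g/H^3\le\frac12\sup g/H^3$, so $g=0$.

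Now evaluate \eqref{e:neck} at $Y_i\to0$. In case (1), $M_i\to0$ and $R$ is arbitrary. In case (2), $m_i$ is bounded below and $\eps_R<\frac12$.
\end{proof}

\section{Through cylindrical singularities}\label{s:cyl}

Throughout this section $n$ is arbitrary and $T<T_*$. We estimate the first and second differences of the levels in $c$, and then prove Theorem~\ref{t:cyl}.

\subsection{First differences}

\begin{Pro}\label{p:first}
There are $c_1,\eps_0>0$ with the following property. Let $|c|,|c+h|\le c_1$, and let $X$ be a regular point of $\cM^c$ with $t_0\le t\le T$ and $|h|\,\Upsilon(X)^2\le\eps_0$. Then, near $X$ at the scale $1/\Upsilon(X)$, the level $c+h$ is the normal graph over $\cM^c$ of a function $\phi_h$, and at $X$
\[
|(\nabla^T)^k\phi_h|\le C_k\,|h|\,\Upsilon^{k+1}\qquad(k\ge0)\, .
\]
\end{Pro}

\begin{proof}
Fix $T'\in(T,T_*)$ and let $\mathcal S$ be the singular set of $\cM^0$ in $\{t\le T'\}$.

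{\it Step 1: monotonicity.} In the neighborhoods of Proposition~\ref{p:BL}(2), the function $t\mapsto u(x,t)$ takes each small value at most once. Near a point of $\mathcal S$, it is therefore strictly increasing if $u<0$ inside the neck, and strictly decreasing otherwise. So $\mathcal S$ has a neighborhood $U$, with a locally constant function $\sigma=\pm1$, in which $\sigma u$ is strictly increasing in $t$ and $H\ne0$ on the regular part of $\cM^0$.

Choose neighborhoods $U_1\Subset U_2\Subset U_3\Subset U$ of $\mathcal S$, with $U_3$ a finite union of open cylinders. For $c_1$ small, the levels $|c|\le c_1$ are smoothly close to $\cM^0$ near $\{t\le T'\}\setminus U_1$, and their speed is bounded below in $\overline{U_3}\setminus U_1$.

{\it Step 2: the time lag.} Let $-c_1\le c<c'\le c_1$. Outside $U_1$, $\cM^{c'}$ is the graph of a function $\phi$ over $\cM^c$. Let $m(t)$ be the supremum of $|\phi|$ outside $U_2$ over the times in $[t_0,t]$. Fix $t_1\le T'$ and put $s=C_0\,m(t_1)$, with $C_0$ large. We claim that on $\overline{U_3}\cap\{t\le t_1\}$
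\begin{align}\label{e:lag}
u(x,t)\le c'\quad\text{implies}\quad u(x,t-\sigma s)<c\, .
\end{align}
Consider first a point of $\partial U_3$. If $u(x,t)\le c$, the claim follows from monotonicity. If $c<u(x,t)\le c'$, then $x$ lies between the two graphs, within $m(t_1)$ of the level $c$. This level crosses $x$ within time $s/2$, and the claim follows again.

By compactness, there is $\eta>0$ such that $u(x,t)\le c'+\eta$ implies $u(x,t-\sigma s)\le c-\eta$ on $\partial U_3\cap\{t\le t_1\}$. Let $\psi_1$ increase continuously from $0$ to $1$ on $[c-\eta,c]$, let $\psi_2$ do so on $[c',c'+\eta]$, and let both be constant elsewhere. Then
\[
\psi_1(u(x,t-\sigma s))\le\psi_2(u(x,t))
\]
on that boundary. Both sides solve \eqref{e:lse}. The set $U_3$ is a cylinder over each of finitely many successive time intervals, and the comparison principle on these gives the inequality inside. This proves \eqref{e:lag}.

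Thus, if a point of $U_3$ is on the level $c'$ at a time $t\le t_1$, it is on the level $c$ at a time within $s$ of $t$. It follows that $|\phi|\le C\,m(t)$ everywhere outside $U_1$.

Let $\chi$ be a cutoff that vanishes near $\overline{U_1}$ and is one outside $U_2$. The function $\phi$ solves $\partial_t\phi=a^{ij}\phi_{ij}+b^i\phi_i+d\,\phi$, with bounded coefficients and $a^{ij}$ uniformly elliptic. The Cauchy--Schwarz inequality gives
\[
(\partial_t-a^{ij}\nabla_i\nabla_j-b^i\nabla_i)(\chi^2\phi^2)\le C\,\phi^2\le C\,m(t)^2\, .
\]
Hence $m(t)^2\le C(c'-c)^2+C\int_{t_0}^tm^2$, and so $m(T')\le C(c'-c)$. Replacing $u$ by $-u$ treats the opposite order of the levels. We conclude:
\begin{enumerate}
\item[($\ast$)] If $|c|,|c+h|\le c_1$ and $(x,t)\in U_3$, with $t\le T'$, is on one of the levels $c$ and $c+h$, then $x$ is on the other at a time within $C|h|$ of $t$.
\end{enumerate}

{\it Step 3: graphs.} Outside $U_2$ the proposition now follows from interior estimates. Let $X\in U_2$. By \eqref{e:Ups} and \cite{W}, $\cM^c$ is a single sheet of bounded geometry at the scale $1/\Upsilon(X)$ in a two-sided parabolic ball about $X$. By ($\ast$), the level $c+h$ is within $C|h|\Upsilon(X)$ of it there.

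It remains to see that the level $c+h$ is a $C^2$-small graph at this scale when $c_1$ and $\eps_0$ are small. If not, there are counterexamples $X_i$ with $c_i,h_i\to0$ and $h_i\Upsilon(X_i)^2\to0$. They converge to a point of $\mathcal S$. The density of $\cM^0$ at this point is at most $\sqrt{2\pi/e}<2$. By monotonicity, the Gaussian density ratios of the levels $c_i+h_i$ near it, at small scales, are bounded by a constant less than $2$. Rescale about $X_i$ by $\Upsilon(X_i)$. By ($\ast$), the limit of the levels $c_i+h_i$ has the same smooth support near the origin as the limit of the levels $c_i$. Its density is an integer less than $2$, so the convergence is smooth. This is a contradiction. Interior estimates now give the bounds.
\end{proof}

\subsection{Second differences}

\begin{Pro}\label{p:second}
If $|c|\le c_1/2$ and $0<h\le c_1/2$, then at the points of $\cM^c$ with $t_0\le t\le T$ and $h\Upsilon^2\le\eps_0$,
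\[
|\phi_h+\phi_{-h}|\le C\,h^2\,\Upsilon^3\, .
\]
\end{Pro}

\begin{proof}
Let $w=(\phi_h+\phi_{-h})/h^2$. By \eqref{e:Ups}, \eqref{e:Q} and Proposition~\ref{p:first}, $|\cL w|\le C\Upsilon^5$ and $|w|\le C\Upsilon/h$. Where $h\Upsilon^2\ge\eps_0/2$, the second bound gives $|w|\le a\Upsilon^3$, with $a$ independent of $c$ and $h$. After increasing $a$, this also holds at $t=t_0$, where $u$ is smooth. So $g=(|w|-a\Upsilon^3)_+$, extended by zero, is admissible, $g/\Upsilon^3$ is bounded, and $\cL g\le C\Upsilon^5$. Now apply Proposition~\ref{p:max}.
\end{proof}

\begin{Cor}\label{c:reg}
Decrease $c_1$. Near each regular point of $\cM^c$, with $|c|\le c_1$ and $t_0\le t\le T$, the function $u$ is $C^{1,1}$ and $\nabla u\ne0$. On the regular part of $\cM^c$, $v=|\nabla u|^{-1}$ is a Jacobi field, and there is a smooth function $v_s$ such that
\begin{gather}
\Upsilon/C\le v\le C\,\Upsilon\, ,\qquad|v_s|\le C\,\Upsilon^3\, ,\label{e:vvs}\\
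|\cL v_s|\le C(n)\,r^{-3}\big(v+r|\nabla^Tv|+r^2|\Hess^T_v|\big)^2\quad\text{at }X\text{, for all }r\le r(X)\, .\label{e:source}
\end{gather}
Moreover, \eqref{e:split} holds at each regular point where $u(\cdot,t)$ is twice differentiable.
\end{Cor}

\begin{proof}
Near a regular point, write the levels as graphs $x_{n+1}=f(x',t,c)$. By Proposition~\ref{p:first}, $f$ and its derivatives in $(x',t)$ are Lipschitz in $c$. The vertical height of the level $c+h$ over the level $c$ is $\phi_h/\langle\nn,e_{n+1}\rangle+O(h^2)$. So Proposition~\ref{p:second} bounds the second differences of $f$ in $c$ by $Ch^2$, and $f\in C^{1,1}$. Since $u$ is Lipschitz, $|f_c|$ is bounded below. Hence $u$ is $C^{1,1}$ and $\nabla u\ne0$.

Take $\nn=\nabla u/|\nabla u|$. Then $\phi_h/h\to v$ locally smoothly, so $\cL v=0$ and $v\le C\Upsilon$. The lower bound for $v$ holds because $|\nabla u|=1/v$ and $|u_t|=|H|/v$ are bounded.

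By \eqref{e:Q}, $\cL(\phi_h+\phi_{-h})/h^2$ converges locally smoothly as $h\to0$. So, for each level, a subsequence of $(\phi_h+\phi_{-h})/h^2$ converges locally smoothly. Its limit $v_s$ satisfies \eqref{e:vvs} and \eqref{e:source}.

At a point of twice differentiability, Taylor expansion along the normal line gives $\phi_h=hv-\frac12h^2v^3\,\Hess_u(\nn,\nn)+o(h^2)$. So $\Hess_u(\nn,\nn)=-v_s/v^3$. Differentiating $\nabla u=\nn/v$ along the level gives the other two terms of \eqref{e:split}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cyl}]
By \eqref{e:Ups}, \eqref{e:vvs} and interior estimates, $|A|\le C\Upsilon$ and $|\nabla^Tv|\le C\Upsilon^2$. So \eqref{e:split} bounds the Hessian on the open set of regular points of the levels $|c|<c_1$. Also $|\nabla u|\le C/\Upsilon$ tends to zero at the singular points.

Let $(x,t)$ be a singular point of the level $c$, and let $y$ be close to $x$. The tangent flow is a shrinking cylinder. So $y$ is inside the neck at time $t-C|y-x|^2$, and it is on the other side of the level at time $t+|y-x|^2$. Hence $u(y,\cdot)=c$ at some time in between. Since $u$ is Lipschitz in time, $|u(y,t)-c|\le C|y-x|^2$. Thus $u(\cdot,t)$ is differentiable at $x$, with zero gradient.

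It follows that $\nabla u(\cdot,t)$ is continuous, vanishes on the closed set of singular points, and is locally $C$-Lipschitz off this set. So it is $C$-Lipschitz on every segment in $\{|u(\cdot,t)|<c_1\}$.

Finally, if $T_*=\infty$, take $T$ after the extinction time of $\cM^0$. Then $|u|$ has a positive lower bound for $t\ge T$, and we decrease $c_1$ below it.
\end{proof}

\section{Non-generic points}\label{s:exotic}

In this section $n=2$ and $T=T_*<\infty$. We consider only $t\le T$. By \cite[Theorems 1.1, 1.2, 1.9 and 1.10]{BK2}, cf.\ \cite{Wa}, the set $\cE$ of non-generic points of $\cM^0$ at time $T$ is finite. Each tangent flow at such a point is $\sqrt{-t}\,S$, where $S$ is a smooth connected embedded shrinker of multiplicity one. It has finitely many ends, each smoothly asymptotic to a regular cone or to a round cylinder, and these ends have disjoint links. Set
\[
\varrho(X)=\min\{1,\operatorname{dist}(X,\cE)\}\, ,\qquad\lambda=|H|+1/\varrho\, ,
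\]
where the distance is parabolic.

\subsection{Blowups}

A {\it blowup} at $X_0\in\cE$ is a nonempty limit, in $\{t\le0\}$, of parabolic rescalings $r_i^{-1}(\cM^{c_i}-X_0)$ with $r_i\to0$ and $c_i\to0$. On a blowup, $\varrho=|X|$ and $\lambda=|H|+1/\varrho$. Rescalings and nonempty limits of blowups are blowups.

We use the existence and uniqueness theorems for one-sided flows of Chodosh, Choi and Schulze, \cite[Section 1.3]{CCS}; compact and asymptotically conical shrinkers are treated in \cite{CCMS}. Let $S$ be as above and let $\Omega$ be a component of $\RR^3\setminus S$. Let $\cN$ be an ancient flow such that $\cN_t\subset\sqrt{-t}\,\Omega$ for $t<0$, and $\cN_t/\sqrt{-t}\to S$ locally smoothly, with multiplicity one, as $t\to-\infty$. Then, for $t<0$:
\begin{enumerate}
\item[(a)] $\cN$ has only cylindrical singularities.
\item[(b)] $\cN_t$ is the boundary, with multiplicity one, of a set whose outward normal satisfies $J:=\langle x,\nn\rangle+2tH>0$ on the regular part.
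\item[(c)] For $t\ll0$, $\cN_t/\sqrt{-t}$ is a normal graph over all of $S$, with small $C^2$ norm.
\end{enumerate}

\begin{Lem}\label{l:blowup}
Let $\cN$ be a blowup at $X_0$.
\begin{enumerate}
\item Every point of $\cN$ other than the origin is regular or cylindrical.
\item For $t\ll0$, $\cN_t$ is smooth and connected, with $|A|\le C/\sqrt{-t}$.
\item If $\cN$ contains the origin, it is a tangent flow of $\cM^0$ at $X_0$.
\end{enumerate}
\end{Lem}

\begin{proof}
We identify $\cN$ as in \cite{CCMS,CCS}. After passing to a subsequence, the $c_i$ have one sign and $r_i^{-1}(\cM^0-X_0)\to\sqrt{-t}\,S$. Then $\cN_t\subset\sqrt{-t}\,\overline\Omega$ for one component $\Omega$. By the monotonicity formula, the entropy of $\cN$ is at most that of $S$. By the Frankel property and the strong maximum principle, each tangent flow of $\cN$ at infinity contains $S$. It is therefore $S$, with multiplicity one.

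Suppose that $\cN_t$ meets $\sqrt{-t}\,S$ for some $t<0$. By the strong maximum principle and the entropy bound, the two flows agree at earlier times. They then agree for all $t<0$, since $S$ has bounded geometry. In this case the lemma follows from the description of the ends: at time $0$, the points of the cones are regular and those of the axes are cylindrical.

Otherwise (a)--(c) hold. It remains to show that each point $(y,0)$ of $\cN$ is regular and has $y\ne0$; cf.\ \cite[Section 8]{CCMS}. Take $t_1\ll0$ and $\eta=R^2-|x|^2-4(t-t_1)$, with $R$ so large that $\eta\ge1$ near $(y,0)$. Then $\cL\eta\le0$ where $\eta\ge0$. At singular points with $t<0$, $|H|$ and hence $J$ tend to infinity. So the minimum principle applies to $J/\eta$, and $J\ge\delta>0$ near $(y,0)$ for $t<0$.

Rescale about $(y,0)$ by scales $\sigma_j\to0$. On the rescaled flows,
\[
\langle y,\nn\rangle\ge\delta-\sigma_j(|x|+2|t|\,|H|)\, .
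\]
For almost every $t<0$, a subsequence of the slices has $\int H^2$ locally bounded and converges to a nonzero shrinking integral varifold $V$. The sets they bound converge to a set $E$. The integral of $(\delta-\langle y,\nn\rangle)_+$ tends to zero on compact sets. Hence $y\ne0$, $|\langle y,\nn_V\rangle|\ge\delta$ almost everywhere, and
\[
\langle y,\nn_E\rangle\,|D1_E|=|\langle y,\nn_V\rangle|\,\mu_V
\]
as measures. So $V$ is $\partial E$ with multiplicity one, and $\langle y,\nn_E\rangle\ge\delta$. Thus $V$ is an entire Lipschitz graph, and so it is a smooth shrinker. The positive function $\langle y,\nn\rangle$ satisfies $L\langle y,\nn\rangle=\frac12\langle y,\nn\rangle$, so $\mu_1\ge-\frac12$ and $V$ is a plane, by \cite{CM1}. Therefore $(y,0)$ is regular.
\end{proof}

We will repeatedly take limits in the following way. Let $c_i\to0$ and $X_i\in\cM^{c_i}$, and pass to a subsequence. If $\varrho(X_i)$ is bounded below, we do not rescale, and the limit flow is $\cM^0$. If $r_i=\varrho(X_i)\to0$, we rescale by $r_i$ about the nearest point of $\cE$, and the limit flow is a blowup. In both cases $X_i$ converges to a point $X_\infty$ that is regular or cylindrical. We call this the {\it limit at the $X_i$}.

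\begin{Lem}\label{l:struct}
\begin{enumerate}
\item There are $c_1>0$ and $C$ so that, for $0<|c|\le c_1$, we have $T_*(c)>T$, and $r\ge1/(C\lambda)$ on the regular part of $\cM^c$ for $t\ge t_0$.
\item If $c_i\to0$ and $(\lambda\varrho)(X_i)\to\infty$ at regular points $X_i\in\cM^{c_i}$, then $X_i$ is $\eps_i$-canonical, with $\eps_i\to0$.
\item For each $\delta>0$, the blowups are a tame family on $(-\infty,-\delta]$.
\end{enumerate}
\end{Lem}

\begin{proof}
Take the limit at a sequence of counterexamples. If $X_\infty$ is regular, then $r(X_i)\ge\varrho(X_i)/C$. If it is cylindrical, Proposition~\ref{p:BL}(2) applies. This gives (1) and (2). The same argument for points on a sequence of blowups, rescaled so that $|X_i|=1$, gives (3).
\end{proof}

By (1), Corollary~\ref{c:reg} applies up to time $T$ on each level with $0<|c|\le c_1$. The constants in \eqref{e:vvs} depend on $c$, and the rest of this section removes that dependence. For each $\delta>0$, they are already uniform on $[t_0,T-\delta]$ as $c\to0$.

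\begin{Lem}\label{l:liou}
There is $N$ with the following property. Let $w\ge0$ be a Jacobi field on a blowup, with $w/\lambda$ bounded on $\{t\le-\delta\}$ for each $\delta>0$.
\begin{enumerate}
\item Either $w>0$ or $w\equiv0$.
\item If $w\le C\lambda\varrho^{-N}$ for $t\le-1$, then $w\equiv0$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Zeros of $w$ spread backward along the regular part, by the strong maximum principle. By Proposition~\ref{p:BL}(1), if $\eps$ is small and $X$ is an $\eps$-canonical zero, there is a zero, no later than $X$, where $|H|\le\frac12|H(X)|$. From a zero with $r(X)\ge r$ we get one that is earlier by a fixed multiple of $r^2$. By tameness, one zero therefore produces zeros at arbitrarily early times. By Lemma~\ref{l:blowup}(2), $w$ then vanishes on whole slices at such times. So $w\equiv0$, by Corollary~\ref{c:comp}.

(2) Let $M(\tau)$ be the supremum of $w/(|H|+\tau^{-1/2})$ at time $-\tau$. Rescaling and applying Corollary~\ref{c:comp} on $[-4,-1]$ gives $M(\tau)\le C_1M(4\tau)$, with the same $C_1$ for all blowups. Choose $N$ with $2^N>C_1$. Then $M(1)\le C_1^kM(4^k)\le C\,C_1^k\,2^{-kN}\to0$, and the same holds for $M(\tau)$ for every $\tau>0$.
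\end{proof}

\subsection{Growth on the core}

Fix $X_0=(x_0,T)\in\cE$. The shrinkers that occur as tangent flows at $X_0$ are compact under smooth convergence on compact sets. Each has $\mu_1<-1$, by \cite{CM1}, since it is not a plane, a round sphere or a round cylinder. As an infimum of Dirichlet eigenvalues, $\mu_1$ is upper semicontinuous. Hence $\beta_0>0$. Fix $\beta\in(0,\beta_0)$, and increase $N$ so that $N\ge\beta$.

Let $d_c>0$ be the distance from $X_0$ to $\cM^c$. Since $u$ changes sign across $\cM^0$, $d_c\to0$ as $c\to0$. For a dyadic number $s=2^{-k}$, the {\it core at scale $s$} is the part of $\cM^c$ with $t=T-s^2$ and $|x-x_0|\le3s$. Define
\[
\kappa(s)=s\,\min\{v(X):X\text{ is in the core at scale }s\}\, .
\]

\begin{Lem}\label{l:growth}
There are $\Lambda\ge1$, a dyadic $r_0$, and $c_1,C>0$ so that the following holds for $0<|c|\le c_1$ and dyadic $\Lambda d_c\le s'\le s\le r_0$. The core at scale $s$ is not empty, $r(X)\ge s/C$ on it, and
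\[
\kappa(s')\ge C^{-1}(s/s')^\beta\,\kappa(s)\, .
\]
\end{Lem}

\begin{proof}
Suppose that $c_i\to0$, $s_i\to0$ and $s_i/d_{c_i}\to\infty$. By Lemma~\ref{l:blowup}(3), the levels rescaled by $s_i$ subconverge to a tangent flow $\sqrt{-t}\,S$, smoothly for $t<0$. Every shrinker meets $\overline B_2$, so the first two claims follow.

For the last claim it suffices, by iteration, to find $k_0$ such that for each $s$ in the range there is $1\le k\le k_0$ with
\begin{align}\label{e:step}
\kappa(2^{-k}s)\ge2^{k\beta}\kappa(s)\, ,\qquad\kappa(2^{-j}s)\ge\kappa(s)/k_0\quad\text{for }1\le j\le k\, .
\end{align}
If this is impossible for all choices of the constants, there is a sequence as above for which \eqref{e:step} fails with $k_0=i$. Rescale, and multiply $v$ by a constant, so that the resulting Jacobi fields $v_i$ have minimum one in $\overline B_3$ at time $-1$.

Choose a smooth connected compact domain $D\subset S$, containing $S\cap\overline B_3$ in its interior, whose first Dirichlet eigenvalue satisfies $-2(\mu_D+1)>\beta$. Let $\varphi$ be the positive eigenfunction. Let $\tilde v$ be the Jacobi field on $\sqrt{-t}\,D$, $t\ge-1$, with zero boundary values, whose initial value is a nonzero bump function $0\le\chi\le1$ supported in $S\cap B_3$. Solving the same problem on the approximating flows and using the maximum principle gives $\liminf v_i\ge\tilde v$, uniformly on compact sets. Now $\tilde v>0$ in the interior for $t>-1$. By the eigenfunction expansion, as $t\uparrow0$,
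\[
(-t)^{-\frac12-\mu_D}\,\tilde v(\sqrt{-t}\,y,t)\to a\,\varphi(y)\, ,\qquad a>0\, .
\]
So $\liminf_i\kappa(2^{-k}s_i)/\kappa(s_i)$ is positive for every $k\ge1$, and it is at least a fixed multiple of $2^{-2k(\mu_D+1)}$ for large $k$. Thus \eqref{e:step} holds for some $k$ and all large $i$, a contradiction.
\end{proof}

Take $r_0$ small compared with the distances between the points of $\cE$, and then $c_1$ so small that $\Lambda d_c\le r_0$. We do not yet know an upper bound for the growth of $\kappa$, so we build one into the weight. For $0<r\le r_0$, set
\begin{align}\label{e:omega}
\omega(r)=\min\big\{(s/r)^N\kappa(s):\ s\text{ dyadic},\ \max\{r,\Lambda d_c\}\le s\le r_0\big\}\, .
\end{align}
Then, with $C$ independent of $c$,
\begin{align}\label{e:doubling}
C^{-1}(r'/r)^\beta\,\omega(r')\le\omega(r)\le(r'/r)^N\omega(r')\qquad\text{for }r\le r'\le r_0\, .
\end{align}
The upper bound is clear. For the lower bound, let $s$ realize $\omega(r)$. If $s\ge r'$, then $\omega(r)\ge(r'/r)^N\omega(r')$. If $s<r'$, let $s'$ be the least dyadic number with $s'\ge r'$. Lemma~\ref{l:growth} gives
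\[
\omega(r)\ge(s/r)^\beta\kappa(s)\ge C^{-1}(s'/r)^\beta\kappa(s')\ge C^{-1}2^{-N}(r'/r)^\beta\omega(r')\, .
\]
By Corollary~\ref{c:reg} on $[t_0,T-r_0^2]$, $\omega(r_0)=\kappa(r_0)$ is bounded above and below, uniformly in $c$. We regard $\omega$ as a function on $\cM^c$: it is $\omega(\varrho)$ within $r_0$ of each point of $\cE$, using the weight for that point, and it is $1$ elsewhere. Then $C^{-1}\varrho^{-\beta}\le\omega\le C\varrho^{-N}$ near each point of $\cE$.

\subsection{Two-sided bounds for $v$}

\begin{Pro}\label{p:twosided}
There are $c_1,C>0$ so that, on $\cM^c$ with $0<|c|\le c_1$ and $t\ge t_0$,
\[
C^{-1}\omega\,\lambda\le v\le C\,\omega\,\lambda\, .
\]
\end{Pro}

\begin{proof}
{\it The upper bound.} For each $c$, $G_c=\sup v/(\omega\lambda)$ is finite, by \eqref{e:vvs}. Suppose that $G_i=G_{c_i}\to\infty$, with $c_i\to0$. Choose $X_i$ where the ratio is at least $G_i/2$, and take the limit at the $X_i$. Let $w_i$ be $v/(G_i\omega(X_i))$, rescaled like $H$. By \eqref{e:doubling},
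\[
w_i\le C\lambda\max\{1,\varrho^{-N}\}\quad\text{on compact sets}\, ,\qquad w_i(X_i)\ge\tfrac12\lambda(X_i)\, .
\]
So $w_i$ subconverges on the regular part of the limit to a Jacobi field $w\ge0$. It suffices to show that $w\equiv0$. Indeed, this contradicts the inequality at $X_i$ directly if $X_\infty$ is regular, and by Lemma~\ref{l:neck}(1) if $X_\infty$ is cylindrical.

If the limit is $\cM^0$, then $w\equiv0$ because \eqref{e:vvs} is uniform on each interval $[t_0,T-\delta]$. Otherwise $r_i=\varrho(X_i)\to0$. Let $s_i$ realize $\omega(r_i)$ in \eqref{e:omega}. There are two cases.
\begin{itemize}
\item $s_i/r_i$ is bounded. Since $\kappa(s_i)\le\omega(r_i)$, there is a point in the core at scale $s_i$ where $w_i\le1/G_i$. These points converge to a regular point, by Lemma~\ref{l:growth}. So $w\equiv0$, by Lemma~\ref{l:liou}(1).
\item $s_i/r_i\to\infty$. For $r_i\le r\le s_i$ we have $\omega(r)\le(s_i/r)^N\kappa(s_i)=(r_i/r)^N\omega(r_i)$. So $w\le\lambda\varrho^{-N}$ where $\varrho\ge1$, and $w\equiv0$, by Lemma~\ref{l:liou}(2).
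\end{itemize}

{\it The lower bound.} Suppose that $v/(\omega\lambda)\to0$ at points $X_i\in\cM^{c_i}$, with $c_i\to0$. Since $u$ is Lipschitz, $v\ge(1+|H|)/C$ on every level. So $r_i=\varrho(X_i)\to0$. Take the limit at the $X_i$, and let $w_i=r_iv/\omega(r_i)$. By the upper bound and \eqref{e:doubling}, $w_i$ subconverges to a Jacobi field $w$ as in Lemma~\ref{l:liou}.

Choose a dyadic $s_i\in[\Lambda r_i,2\Lambda r_i]$. As $r_i\ge d_{c_i}$, it is allowed in \eqref{e:omega}. Hence $w_i\ge(2\Lambda)^{-N-1}$ on the core at scale $s_i$. So $w\not\equiv0$, and thus $w>0$. But $w_i(X_i)/\lambda(X_i)\to0$. This is impossible if $X_\infty$ is regular, and it contradicts Lemma~\ref{l:neck}(2) if $X_\infty$ is cylindrical.
\end{proof}

By Lemma~\ref{l:struct}(1), interior estimates, \eqref{e:doubling} and \eqref{e:source}, we now have, uniformly in $c$,
\begin{align}\label{e:derivs}
|A|\le C\lambda\, ,\qquad|\nabla^Tv|\le C\,\omega\,\lambda^2\, ,\qquad|\cL v_s|\le C\,\omega^2\lambda^5\, .
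\end{align}

\subsection{The double normal part}

\begin{Pro}\label{p:dn}
There are $c_1,C>0$ so that $|v_s|\le C\,\omega^2\lambda^3$ on $\cM^c$, for $0<|c|\le c_1$ and $t\ge t_0$.
\end{Pro}

\begin{proof}
For each $c$, $G_c=\sup|v_s|/(\omega^2\lambda^3)$ is finite, by \eqref{e:vvs}. Suppose that $G_i=G_{c_i}\to\infty$, with $c_i\to0$, and choose $X_i$ where the ratio is at least $G_i/2$.

Suppose first that $(\lambda\varrho)(X_i)\to\infty$. Then $X_i$ is $\eps_i$-canonical, with $\eps_i\to0$. For any fixed $R$ and large $i$, we have $\lambda\le2|H|$ and $\omega\le C\omega(X_i)$ on $\cP_{R/|H(X_i)|}(X_i)$, with $C$ independent of $R$. So, with $M=C'G_i\omega(X_i)^2$, we have $|v_s|\le M|H|^3$ and $\cL|v_s|\le CG_i^{-1}M|H|^5$ there. Lemma~\ref{l:semi} with $\theta<1/(2C')$ contradicts the choice of $X_i$.

So $(\lambda\varrho)(X_i)$ is bounded, and the limit at the $X_i$ has $X_\infty$ regular. Rescale $v_s/(G_i\omega(X_i)^2)$ like $H^3$. By \eqref{e:derivs}, these functions subconverge on the regular part to a Jacobi field $w$ with $w(X_\infty)\ne0$. If the limit flow is $\cM^0$, this is impossible, since \eqref{e:vvs} is uniform on each interval $[t_0,T-\delta]$.

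Thus the limit is a blowup. The functions $r_iv/\omega(r_i)$ subconverge to a positive Jacobi field $\hat v$ on it. By Proposition~\ref{p:twosided} and \eqref{e:doubling},
\[
|w|\le C\,\hat v^2\lambda\, ,\qquad\hat v\le C\lambda\max\{1,\varrho^{-N}\}\, .
\]
At time $-\tau$, with $\tau$ large, $\lambda^2\le C/\tau$ by Lemma~\ref{l:blowup}(2). So $|w|\le C\tau^{-1}\hat v$ at that time. By Corollary~\ref{c:comp}, this inequality persists for $-\tau\le t<0$. Letting $\tau\to\infty$ gives $w\equiv0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:decay}]
By Theorem~\ref{t:cyl} we may assume that $T=T_*<\infty$. Let $t<T$. Theorem~\ref{t:cyl}, applied at each level, shows that $u(\cdot,t)$ is locally $C^{1,1}$ on $\{|u|<c_1\}$. Its Hessian vanishes almost everywhere on the zero level and on the critical set, which contains the singular points of all the levels. At the remaining points of twice differentiability, \eqref{e:split}, \eqref{e:derivs} and Propositions~\ref{p:twosided} and~\ref{p:dn} give
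\[
|\Hess_u|\le C\Big(\frac{\lambda}{\omega\lambda}+\frac{\omega\lambda^2}{\omega^2\lambda^2}+\frac{\omega^2\lambda^3}{\omega^3\lambda^3}\Big)=\frac{3C}\omega\, .
\]
This is bounded, and it is at most $C\varrho^\beta$ near each point of $\cE$. Since $u(\cdot,t)\to u(\cdot,T)$ uniformly, the same bounds hold at time $T$.
\end{proof}

\section{After the first non-generic time}

\begin{proof}[Proof of Corollary~\ref{c:global}]
Let $Z$ consist of the critical values of $u_0$ and the regular values $c$ with $T_*(c)<\infty$. If $c\notin Z$, then the level $c$ and all nearby levels are extinct at some time $T$. By Lemma~\ref{l:tame}, nearby values are not in $Z$. So $Z$ is closed.

By Lemma~\ref{l:struct}(1), each regular value in $Z$ is a strict local minimum of the function $c\mapsto T_*(c)$. A function of one variable has at most countably many of these. The Hessian bound follows from Theorem~\ref{t:cyl} and the compactness of $I$.
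\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
By \cite[Theorem 1.1 and Section 4]{IW}, there is a closed surface $\Sigma\subset\RR^3$ with the following properties. At its first singular time $T$ there is exactly one singular point $x_0$, the tangent flow there is asymptotically conical, and the level set flow fattens at time $T$. Choose any $u_0$ satisfying ($\star$) with zero set $\Sigma$. Then $T_*=T$.

By \cite{ChS}, the zero level $\Sigma_T$ is smooth except for an isolated conical singularity at $x_0$. By \cite[Theorem 1.2]{CDS}, the outer and inner flows $M^\pm_t$ are smooth on some interval $(T,T+\delta)$. They do not cross, and $\{u=0\}$ is the region between them.

By the strong maximum principle, a component of one of these flows that touches the other coincides with a component of the other at all earlier times in $(T,T+\delta)$. There are finitely many components, and the level fattens. So some component $M'_t$ of one flow is disjoint from the other flow on $(T,T+\delta)$.

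As $t\downarrow T$, $M'_t$ cannot converge to the single point $x_0$, by comparison with small spheres. So it accumulates at a regular point $x_1$ of $\Sigma_T$. Near $(x_1,T)$ each of $M^\pm$ is a single smooth graph, by \cite{W}. These two graphs are disjoint for $t>T$, and $u\equiv0$ between them. This gives points $(x_j,t_j)\to(x_1,T)$ with $t_j>T$ where $\nabla u=0$.

On the other hand, Proposition~\ref{p:twosided} gives $|\nabla u|\ge1/(C\omega\lambda)$ on the nonzero levels at time $T$, and $\omega\lambda$ is bounded near $x_1$. Since $\nabla u(\cdot,T)$ is continuous, $\nabla u(x_1,T)\ne0$.

Finally, $u$ is Lipschitz in time. By interpolation, a Hessian bound on $\{|u|<c_1\}$ up to a time beyond $T$ would make $\nabla u$ continuous at $(x_1,T)$. So no such bound holds.
\end{proof}

\end{document}
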